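\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage[T1]{fontenc}

\def\R{\mathbb R}
\def\G{\mathbb G}
\def\K{\mathcal K}
\def\Lap{\mathcal L}
\def\osc{\operatorname{osc}}
\def\supp{\operatorname{supp}}
\def\Abn{\mathrm{Abn}^{min}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Minimizing Sard Conjecture for Generic Metrics on Arbitrary Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every totally nonholonomic smooth distribution satisfies the Minimizing Sard Conjecture once it is equipped with a generic complete metric. A generic conformal change of any given metric suffices. This follows from a result valid for all complete sub-Riemannian structures: at almost every end-point, each minimizing geodesic has contact of infinite order with a normal geodesic.
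\end{abstract}

\section{Introduction}

Let $M$ be a smooth connected manifold of dimension $n\geq 3$, let $\Delta$ be a totally nonholonomic smooth distribution of rank $m<n$ on $M$, and let $g$ be a smooth metric over $\Delta$. We write $d_{SR}$ for the associated distance and call $g$ complete if $d_{SR}$ is. In that case any two points are joined by a minimizing geodesic, that is, by a shortest horizontal path with constant speed. Such a path is normal (the projection of a trajectory of the sub-Riemannian Hamiltonian), or singular (a critical point of the end-point mapping), or both. Our reference for these notions is \cite{abb}.

Given $x\in M$, let $\Abn(x)$ be the set of end-points of the singular minimizing geodesics issued from $x$. Its size decides whether $d_{SR}(x,\cdot)$ is differentiable almost everywhere \cite[\S 3.4]{rifford}, and it is the subject of the following problem (see \cite{rt,agrachev14,rifford}):\\

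\noindent {\bf Minimizing Sard Conjecture.} If $g$ is complete, then all the sets $\Abn(x)$ are Lebesgue negligible.\\

Building on work of Rifford and Tr\'elat \cite{rt}, Agrachev \cite{agrachev09} proved that $\Abn(x)$ is closed and nowhere dense. The main cases in which the literature shows it to be negligible are the following:
\begin{itemize}
\item[(i)] The distribution is medium-fat \cite{as99,al09}, or it has co-rank at most $2$. The second case is a consequence of a theorem of Rifford \cite{rifford}, which applies when the minimizing geodesics to almost every point carry at most one line of abnormal lifts satisfying the Goh condition.
\item[(ii)] The distribution is generic \cite{ag01,cjt,rifford}.
\item[(iii)] The structure is left-invariant on a group of a special type, such as a Carnot group of step at most $3$ \cite{lmopv}, a Carnot group of rank $2$ and step $4$ \cite{bv}, or a metabelian group with a distribution of rank $2$ \cite{llnpr}.
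\end{itemize}

In all these cases a hypothesis on $\Delta$ keeps the relevant singular paths under control. No such control is available in general. Lerario, Rizzi and Tiberio \cite{lrt} constructed a smooth distribution whose singular paths from one point reach the whole manifold, and Wang and Zelenko \cite{wz} gave an equiregular example. Changing the metric has no effect on the singular paths, and some of them are locally minimizing for every metric \cite{ls}.

We show that the conjecture is nevertheless true for every distribution, provided that the metric is generic. We allow a nonempty closed set $S\subset M$ in place of $x$, and denote by $\Abn(S)$ the set of $y\in M\setminus S$ such that some shortest horizontal path from $S$ to $y$ is singular. Spaces of functions and of metrics carry the Whitney $C^\infty$ topology.

\begin{theorem}\label{THM}
Let $\Delta$ be any totally nonholonomic smooth distribution on $M$. There is a dense $G_\delta$ set $\mathcal R$ of smooth metrics over $\Delta$ such that, for every complete $g\in\mathcal R$ and every nonempty closed set $S\subset M$, the set $\Abn(S)$ is negligible. In particular, these metrics satisfy the Minimizing Sard Conjecture at every point. Moreover, for every smooth metric $g$ over $\Delta$, the set of $\phi\in C^\infty(M)$ with $e^{\phi}g\in\mathcal R$ is residual.
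\end{theorem}

There is no assumption on the rank, the step, the growth vector or the singular paths of $\Delta$, and $\Delta$ is not perturbed. The characterizations of the conjecture given in \cite[\S 3.4]{rifford} yield:

\begin{corollary}\label{COR1}
If $g\in \mathcal R$ is complete, then for every $x\in M$ the function $d_{SR}(x,\cdot)$ is smooth on an open set of full measure.
\end{corollary}

Theorem \ref{THM} comes from a result which involves no genericity at all. Following \cite{abr}, a smooth horizontal path is called {\it ample} at a point if its linearized control system satisfies the Kalman rank condition there (see Section \ref{SECAmple}). This is a condition on a finite jet of the path which prevents it from being singular.

\begin{theorem}\label{THMcontact}
Let $(\Delta,g)$ be any complete smooth sub-Riemannian structure on $M$ and let $S\subset M$ be a nonempty closed set. For almost every $y\in M\setminus S$ and every minimizing geodesic $\gamma:[-1,0]\to M$ from $S$ to $y$, there is a nonconstant normal geodesic $\bar\gamma$ such that, in a chart,
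\[
\gamma(s)-\bar\gamma(s)=O(|s|^k)\quad\mbox{as } s\to0, \qquad \forall k\in\mathbb N.
\]
If $\gamma$ is singular, then $\bar\gamma$ is not ample at $y$.
\end{theorem}

This gives a criterion which refers only to the Hamiltonian flow, and not to minimality.

\begin{corollary}\label{COR2}
Let $(\Delta,g)$ be complete. Assume that, for almost every $y\in M$, all nonconstant normal geodesics through $y$ are ample at $y$. Then $\Abn(S)$ is negligible for every nonempty closed set $S$.
\end{corollary}

A transversality argument shows that generic metrics satisfy this criterion, so the work lies in Theorem \ref{THMcontact}. As in \cite{rt,rifford}, we study the distance function rather than the singular paths. We regard $d_{SR}(S,\cdot)^2/2t$ as a solution of a Hamilton--Jacobi equation and lift it to a nilpotent group on which one can zoom in along any polynomial control without changing the equation. The normalized solutions then form a compact set. For each of them we find an open set where the minimizers belong to a finite-dimensional analytic family. Since minimizers do not cross, the sub-Laplacian of the solution is a measure on that set. Further zooms produce solutions $F$ for which $e^{-F}$ solves a hypoelliptic heat equation, and these are smooth. Thus every solution becomes very flat on a set of positive measure. Compactness and a martingale argument upgrade this to flatness off a set whose measure is a power of the scale, and flatness forces minimizers to be normal to high order.

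Several ingredients have known sources. The link between subgradients and normal geodesics is from \cite{rt}, and the use of a geodesic of maximal rank is from \cite{agrachev09}. The lifting follows Rothschild and Stein \cite{rs}, and the passage to $e^{-F}$ is the Hopf--Cole transformation. Iterating a gain on a set of positive measure is familiar from the $W^{2,\epsilon}$ estimate of Lin \cite{lin}.\\

Section \ref{SECZoom} introduces the group, its zooms and the compact set of solutions. Section \ref{SECLap} deals with the sub-Laplacian and Section \ref{SECFlat} with the flatness estimate. Theorems \ref{THMcontact} and \ref{THM} are proved in Sections \ref{SECContact} and \ref{SECGeneric}, and Section \ref{SECComments} contains some comments. Two auxiliary results are proved in the appendices.

\section{Zooms and Hamilton--Jacobi solutions}\label{SECZoom}

In Sections \ref{SECZoom}--\ref{SECFlat} we fix integers $D\geq2$ and $N\geq 2D+2$. We denote by $\mathcal P_D$ the space of polynomial maps $\R\to\R^m$ of degree at most $D$.

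\subsection{A nilpotent group and its zooms}

Give weight $1$ to a generator $e_0$ and weight $D+1$ to generators $e_1,\ldots,e_m$. Let $\mathfrak g$ be the free Lie algebra on $e_0,\ldots,e_m$ modulo the brackets of weight greater than $N$. Let $\G$ be the corresponding simply connected group, $o$ its identity, and $E_0,\ldots,E_m$ the left-invariant vector fields given by the generators. We set
\[
EF:=(E_1F,\ldots,E_mF),\qquad \Lap:=E_1^2+\cdots+E_m^2.
\]
We identify $\G$ with $\mathfrak g$ by the exponential map, so that the Lebesgue measure is bi-invariant. The {\it time} is the homomorphism $t:\G\to\R$ with $E_0t=1$ and $Et=0$. We fix a Euclidean norm on $\mathfrak g$ with $|t(x)|\leq|x|$.

A curve in $\G$ is {\it horizontal} if it is tangent to the span of $E_0,\ldots,E_m$. It is a {\it trajectory} with control $u\in L^2$ if $\dot\gamma=E_0+\sum_{i\geq 1} u_iE_i$, and then its {\it action} is $\frac12\int|u|^2$.

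Horizontal curves issued from $o$ are the lifts of paths $(t,\mathbf x)$ in $\R\times\R^m$ issued from the origin. The end-point of the lift determines the iterated integrals of the path of weight at most $N$ and is determined by them, polynomially in both directions \cite{chen}. Given $h,\delta>0$ and $P\in\mathcal P_D$, consider the substitution
\[
(t,\mathbf x)\longmapsto\Bigl(ht,\ h\delta\,\mathbf x+\int_0^{ht}P\Bigr).
\]
It replaces $d\mathbf x$ by $h\delta\,d\mathbf x+hP(ht)\,dt$, and $t^jdt$ has weight $j+1\leq D+1$ for $j\le D$. By the shuffle formula, it turns iterated integrals of weight at most $N$ into linear combinations of such integrals. The inverse substitution has the same form. We thus obtain a polynomial diffeomorphism $\pi_{h,\delta,P}$ of $\G$. A {\it zoom} is a map
\[
\theta(x)=z\,\pi_{h,\delta,P}(x)\qquad\mbox{with } z\in\G,
\]
and we write $\theta=(z,h,\delta,P)$. Zooms form a finite-dimensional Lie group, on which $h$ and $\delta$ are multiplicative. They preserve horizontal curves. If a trajectory has control $u(s)$ at time $s$, then its image is a trajectory with control
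\begin{equation}\label{control}
P(hs)+\delta u(s)\quad\mbox{at time}\quad t(z)+hs.
\end{equation}

Since $N\geq 2D+1$, there is a polynomial $\chi_\theta$ on $\G$ with $\chi_\theta(o)=0$, $E\chi_\theta=h\delta P(ht)$ and $E_0\chi_\theta=\frac h2|P(ht)|^2$. By (\ref{control}), the action of $\theta\circ\gamma$ equals $h\delta^2$ times the action of $\gamma$, plus the increment of $\chi_\theta$ along $\gamma$. We therefore let zooms act on functions by
\[
\theta^*F:=\frac{F\circ\theta-\chi_\theta}{h\delta^2}.
\]
Up to an additive constant, $(\theta\circ\theta')^*F=\theta'^*(\theta^*F)$. We also have
\begin{equation}\label{scaling}
E(\theta^*F)=\frac{(EF)\circ\theta-P(ht)}{\delta},\qquad \Lap(\theta^*F)=h\,(\Lap F)\circ\theta,
\end{equation}
and $\theta^*$ preserves the equation
\begin{equation}\label{HJ}
E_0F+\tfrac12|EF|^2=0.
\end{equation}

\subsection{Solutions and subgradients}

Trajectories cannot run backward in time, and for this reason we have to allow discontinuous solutions of (\ref{HJ}). A trajectory is {\it calibrated} by a function $F$ if its action equals the increment of $F$ between its end-points. A {\it solution} on an open set $O\subset\G$ is a bounded lower semicontinuous function $F$ on $O$ with the following properties:
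\begin{itemize}
\item[(S1)] The increment of $F$ along any trajectory in $O$ is at most the action.
\item[(S2)] For every open set $V\Subset O$ and every $y\in V$, there is a calibrated trajectory in $\overline V$ from a point of $\partial V$ to $y$.
\end{itemize}
Restrictions and zooms of solutions are solutions, and sub-arcs of calibrated trajectories are calibrated. A calibrated trajectory has action at most $\osc F$, so if its duration is $\tau\le1$ then its length is $O(\sqrt\tau)$. Hence, given a compact subset of $O$, for all small $\tau$ each of its points is the end of a calibrated trajectory of duration $\tau$, and all such trajectories stay in a compact subset of $O$.

By Krener's theorem \cite[Chapter 8]{as04}, for each $\epsilon>0$ there is a nonempty open set $U_\epsilon$ of points that are reached from $o$ by trajectories contained in $\{|x|<\epsilon\}$ and of action less than $\epsilon$. For $y\in O$ and small $\epsilon$, (S1) gives
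\begin{equation}\label{cone}
F\leq F(y)+\epsilon\quad\mbox{on } yU_\epsilon.
\end{equation}

For a control $u$ on $[-\tau,0]$, let $\gamma_u$ be the trajectory with $\gamma_u(0)=o$, and define linear maps $\mathcal Y^u(s):\R^m\to\mathfrak g$ by
\[
\mathcal Y^u(s)v:=\mathrm{Ad}_{\gamma_u(s)}\sum_{i=1}^m v_ie_i.
\]
The first variation formula reads
\begin{equation}\label{variation}
\gamma_u(-\tau)\,\gamma_{u+\epsilon v}(-\tau)^{-1}=\exp\Bigl(\epsilon\int_{-\tau}^0\mathcal Y^uv+O(\epsilon^2)\Bigr).
\end{equation}
We call $\lambda\in\mathfrak g^*$ a {\it subgradient} of $F$ at $y$ if $F(y\exp\xi)\geq F(y)+\lambda(\xi)+o(|\xi|)$. A bounded lower semicontinuous function has subgradients at a dense set of points. Suppose that $F$ satisfies (S1), that $\lambda$ is a subgradient at $y$ and that $y\gamma_u$ is calibrated. Applying (S1) to the controls $u+\epsilon v$, with the starting point fixed, we get from (\ref{variation}) that
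\begin{equation}\label{normal}
u=\lambda\circ\mathcal Y^u.
\end{equation}
This is a polynomial differential equation for $\gamma_u$. We denote the resulting control by $u_\lambda$. It is unique, and analytic in $(s,\lambda)$ on its open domain of definition.

If moreover $F$ is differentiable at $y$, then $u(0)=EF(y)$. Differentiating the calibration identity at $s=0$ then shows that (\ref{HJ}) holds at $y$.

\subsection{A compact set of solutions}

Let $B:=\{|x|<1\}$ and let $\K$ be the set of solutions $F:B\to[0,1]$. We equip $\K$ with epi-convergence: $F_k\to F$ means that $\liminf F_k(y_k)\geq F(y)$ whenever $y_k\to y\in B$, and that every $y\in B$ has a {\it recovery sequence} $y_k\to y$ with $F_k(y_k)\to F(y)$. The lower semicontinuous functions $B\to[0,1]$ form a compact metrizable space for this convergence (see \cite[Chapters 4 and 7]{rw}). We write $\overline F$ for the upper semicontinuous envelope of $F$.

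\begin{proposition}\label{PROPcompact}
The set $\K$ is compact. If $F_k\to F$ in $\K$ and $y_k\to y\in B$, then
\begin{equation}\label{squeeze}
F(y)\leq\liminf F_k(y_k)\leq\limsup F_k(y_k)\leq\overline F(y).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{PROPcompact}]
Let $F$ be an epi-limit of functions $F_k\in\K$. To obtain (S1), translate the given trajectory on the left so that it starts along a recovery sequence, and pass to the limit. To obtain (S2), take a recovery sequence for $y$ and the corresponding calibrated trajectories. Their durations are bounded and their controls are bounded in $L^2$. Along a subsequence, the controls converge weakly and the trajectories converge uniformly. By lower semicontinuity, the action of the limit is at most the increment of $F$, so the limit is calibrated.

For the last inequality of (\ref{squeeze}), pick $x$ with $y\in xU_\epsilon$ and a recovery sequence $x_k\to x$. For large $k$ we have $y_k\in x_kU_\epsilon$, so $\limsup F_k(y_k)\leq F(x)+\epsilon$ by (\ref{cone}). It remains to let $\epsilon$ tend to $0$.
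\end{proof}

We fix a smooth probability density $\mu$ with compact support in $B$ and set $\Omega:=\{\mu>0\}$. We identify densities with measures, and for a zoom $\theta$ we write $\mu_\theta$ for the density of $\theta_*\mu$. The {\it heat defect} of $F\in\K$ is
\[
\mathfrak d(F):=\sup\Bigl\{\Bigl|\int e^{-F}\bigl(E_0+\tfrac12\Lap\bigr)\varphi\Bigr|\ \Big\vert\ \varphi\in C_c^\infty(\Omega),\ |\varphi|\leq\mu\Bigr\}.
\]

\begin{proposition}\label{PROPheat}
If $F_k\to F$ in $\K$ and $\mathfrak d(F_k)\to0$, then $F$ is smooth on $\Omega$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{PROPheat}]
Along a subsequence, $e^{-F_k}$ converges weakly-$*$ in $L^\infty$ to a function $e^{-G}$, and $(E_0-\frac12\Lap)e^{-G}=0$ on $\Omega$. By H\"ormander's theorem \cite{hormander}, we may take $G$ smooth on $\Omega$. By (\ref{squeeze}) and Fatou's lemma, $F\leq G\leq\overline F$ almost everywhere on $\Omega$, hence everywhere by semicontinuity. For $y\in\Omega$, (\ref{cone}) gives $G\leq\overline F\leq F(y)+\epsilon$ on the open set $yU_\epsilon$. Letting $\epsilon$ tend to $0$, we find $G(y)\leq F(y)$. Thus $F=G$ on $\Omega$.
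\end{proof}

\section{Sub-Laplacians of solutions}\label{SECLap}

We show here that the sub-Laplacian of any solution is a measure on some open set. We need this fact in the following form:

\begin{proposition}\label{PROPmeasure}
Let $F$ be a solution on a nonempty open set $O$. There are a nonempty open set $O'\subset O$ and a sequence of locally semiconcave functions $F_R$ on $O'$, increasing pointwise to $F$, which satisfy (\ref{HJ}) almost everywhere and are such that the measures $\Lap F_R$ have uniformly bounded total variation on $O'$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{PROPmeasure}]
The proof has four steps.\\

\noindent Step 1: A finite-dimensional family of controls.\\
Fix a ball $O_0\Subset O$, and $\tau>0$ so small that calibrated trajectories of duration $\tau$ ending in $O_0$ exist and stay in a compact subset of $O$. By (\ref{normal}), a point of $O_0$ at which $F$ has a subgradient is the end of exactly one of them. We call its control the control of the point. The {\it rank} of a control $u$ is the dimension of the space of functions $\{\lambda\circ\mathcal Y^u\,\vert\,\lambda\in\mathfrak g^*\}$ on $[-\tau,0]$.

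Among the points of $O_0$ with a subgradient, choose $y_0$ whose control $u_0$ has maximal rank $r$. Choose a subspace $\Lambda\subset\mathfrak g^*$ of dimension $r$ on which $\lambda\mapsto\lambda\circ\mathcal Y^{u_0}$ is injective. Then $u_0=u_{\ell_0}$ for a unique $\ell_0\in\Lambda$. Let $\mathcal B\subset\Lambda$ be a closed ball centered at $\ell_0$, so small that for $\ell\in\mathcal B$ the control $u_\ell$ is defined on $[-\tau,0]$ and $\lambda\mapsto\lambda\circ\mathcal Y^{u_\ell}$ is injective on $\Lambda$.

Let $y_k\to y_0$ be points with subgradients such that $\limsup F(y_k)\leq F(y_0)$, and let $u_k$ be their controls. By lower semicontinuity, any weak limit point of $u_k$ gives a calibrated trajectory ending at $y_0$. Hence $u_k\rightharpoonup u_0$, and $\mathcal Y^{u_k}\to\mathcal Y^{u_0}$ uniformly. For large $k$, the maps $\lambda\mapsto\lambda\circ\mathcal Y^{u_k}$ are thus injective on $\Lambda$, with uniformly bounded inverses. Since $u_k$ has rank at most $r$, the image of $\Lambda$ equals that of $\mathfrak g^*$, which contains $u_k$. So $u_k=u_{\ell_k}$ with $\ell_k\in\Lambda$, and $\ell_k\to\ell_0$.

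In view of (\ref{cone}), the open set $O_1:=y_0U_\epsilon\subset O_0$ has the following property if $\epsilon$ is small: the control of every point of $O_1$ with a subgradient is $u_\ell$ for some $\ell\in\mathcal B$.\\

\noindent Step 2: Regularization.\\
Take a ball $O_2\Subset O_1$ and $\epsilon_1>0$ such that $\{|x|\leq\epsilon_1\}\,\overline{O_2}\subset O_1$. For large integers $R$, set
\[
F_R(y):=\min_{|x|\leq\epsilon_1}\bigl\{F(xy)+R|x|^2\bigr\}\qquad\forall y\in O_2.
\]
Any minimizer $x$ satisfies $R|x|^2\leq\osc F$, so $|x|\le\epsilon_1/2$. It follows that $F_R$ is locally semiconcave and that $F$ has a subgradient at $xy$. The functions $F_R$ increase to $F$, and they satisfy (S1) by left invariance. If $u_\ell$, with $\ell\in\mathcal B$, is the control of $xy$, then
\[
F_R\bigl(y\gamma_{u_\ell}(s)\bigr)\leq F\bigl(xy\gamma_{u_\ell}(s)\bigr)+R|x|^2=F_R(y)-\frac12\int_s^0|u_\ell|^2.
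\]
So $y\gamma_{u_\ell}$ is calibrated by $F_R$ as long as it stays in $O_2$. We fix a ball $O_3\Subset O_2$ and $s_0\in(0,\tau/2)$ such that $y\gamma_{u_\ell}([-2s_0,0])\subset O_2$ for all $y\in O_3$ and $\ell\in\mathcal B$. These choices do not depend on $R$.\\

\noindent Step 3: The backward flow.\\
Let $\mathcal D$ be the set of $y\in O_3$ at which $F_R$ is differentiable, and let $\lambda(y)\in\mathfrak g^*$ be the differential. By (\ref{normal}), each $y\in\mathcal D$ is the end of exactly one trajectory of duration $2s_0$ calibrated by $F_R$. By Step 2 and analyticity, $u_{\lambda(y)}=u_{\ell(y)}$ on $[-\tau,0]$ for some $\ell(y)\in\mathcal B$. We have $\ell(y)=\Psi(\lambda(y))$, where $\Psi(\lambda)$ is the element $\ell\in\Lambda$ which minimizes $\|u_\lambda-\ell\circ\mathcal Y^{u_\lambda}\|_{L^2}$. The map $\Psi$ is smooth near every $\lambda(y)$. By Alexandrov's theorem, $\lambda(\cdot)$ is differentiable relative to $\mathcal D$ almost everywhere, hence so is $\ell(\cdot)$.

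For $s\in[0,s_0]$, define $T_s:\mathcal D\to O_2$ by $T_s(y):=y\gamma_{u_{\ell(y)}}(-s)$. This map is injective. Indeed, if $T_s(y)=T_s(y')$, we can follow the trajectory of $y'$ on $[-2s_0,-s]$ and that of $y$ on $[-s,0]$. The result is calibrated and ends at $y$. By uniqueness, the two controls agree on $[-2s_0,-s]$. By analyticity they agree everywhere, so $y=y'$. If $J(s,y)$ denotes the Jacobian determinant of $T_s$, the area formula \cite[3.1.8 and 3.2.5]{federer} gives
\begin{equation}\label{area}
\int_{O_3}|J(s,y)|\,dy\leq\mathrm{vol}(O_2)\qquad\forall s\in[0,s_0].
\end{equation}

\noindent Step 4: The bound on the sub-Laplacian.\\
By the Cauchy--Binet formula,
\[
J(s,y)=\sum_\alpha c_\alpha(y)\,\varphi_\alpha(s,y,\ell(y)),
\]
where the $\varphi_\alpha$ are the maximal minors of the differential of $(y,\ell)\mapsto y\gamma_{u_\ell}(-s)$. They are analytic near $[0,s_0]\times\overline{O_3}\times\mathcal B$ and do not depend on $R$. We apply Proposition \ref{PROPBernstein} to $\sum c_\alpha\varphi_\alpha(s,y,\ell)$, with parameters $y$, $\ell$ and a unit vector $c$. By homogeneity in $c$, there is a constant $C$, independent of $R$, such that
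\[
|\partial_sJ(0,y)|\leq C\int_0^{s_0}|J(s,y)|\,ds\qquad\mbox{for a.e. } y\in O_3.
\]
The derivative of $T_s$ at $s=0$ is $-E_0-\sum_{i\ge1}(E_iF_R)E_i$, and the fields $E_0,\ldots,E_m$ are divergence free. So $-\partial_sJ(0,\cdot)$ is the density of the absolutely continuous part of $\Lap F_R$. By (\ref{area}), it is bounded in $L^1(O_3)$. The singular part of $\Lap F_R$ is nonpositive, by semiconcavity. Hence the positive part of $\Lap F_R$ has bounded mass on $O_3$.

Finally, let $O'\Subset O_3$ be a ball and let $\varphi\in C^\infty_c(O_3)$ be nonnegative and equal to $1$ on $O'$. Since $\int\varphi\,d(\Lap F_R)=\int F_R\,\Lap\varphi$ is bounded, the negative part of $\Lap F_R$ has bounded mass on $O'$.
\end{proof}

We say that a zoom $\theta$ is {\it admissible} for $F\in\K$ if $\theta(B)\subset B$ and $\osc_B\theta^*F\leq1$. In that case $F_\theta:=\theta^*F-\inf_B\theta^*F$ belongs to $\K$.

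\begin{proposition}\label{PROPdefect}
For every $F\in\K$, there are a nonempty open set $O'\subset\Omega$ and a finite measure $\mathfrak m$ on $O'$ such that every admissible zoom $\theta=(z,h,\delta,P)$ with $\theta(B)\subset O'$ satisfies
\[
\mathfrak d(F_\theta)\leq 2h\int\mu_\theta\,d\mathfrak m.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{PROPdefect}]
Apply Proposition \ref{PROPmeasure} on $\Omega$, and pass to a subsequence along which $|\Lap F_R|$ converges weakly to a measure $\mathfrak m$ on $O'$. The continuous functions $G_R:=\theta^*F_R-\inf_B\theta^*F$ increase to $F_\theta\geq0$. Hence $G_R\geq-1$ on the compact set $\supp\mu$ for large $R$. Since $G_R$ is locally semiconcave and satisfies (\ref{HJ}) almost everywhere, we have
\[
\bigl(E_0-\tfrac12\Lap\bigr)e^{-G_R}=\tfrac12e^{-G_R}\,\Lap G_R
\]
as measures. By (\ref{scaling}), every test function with $|\varphi|\leq\mu$ satisfies
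\[
\Bigl|\int e^{-G_R}\bigl(E_0+\tfrac12\Lap\bigr)\varphi\Bigr|\leq2\int\mu\,d|\Lap G_R|=2h\int\mu_\theta\,d|\Lap F_R|.
\]
We conclude by letting $R$ tend to infinity.
\end{proof}

\section{Flatness of solutions}\label{SECFlat}

If a zoom with small $\delta$ is admissible, then on its image the minimizers follow a polynomial control with precision $\delta$ during a time of order $h$. The next result, which is the heart of the paper, says that at most points one can achieve $\delta\leq h^{D-1}$.

\begin{proposition}\label{PROPflat}
There are $c,C>0$ such that the following holds for all $F\in\K$ and $H\in(0,1/2)$. The union of the sets $\theta(\Omega)$, over the zooms $\theta$ which are admissible for $F$ and satisfy
\begin{equation}\label{range}
H^2\leq h\leq H,\qquad h^D\leq\delta\leq h^{D-1},
\end{equation}
has $\mu$-measure at least $1-CH^c$.
\end{proposition}

\subsection{Splittings}

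A {\it dilation} is a zoom with $\theta(B)\subset B$, $P=0$ and $h\delta^2=1$. For a dilation we have $\theta^*F=F\circ\theta$, so it is admissible for every $F\in\K$. A zoom is {\it strictly admissible} for $F$ if
\[
\theta(\overline B)\subset B\qquad\mbox{and}\qquad\max_{\overline B}\overline{\theta^*F}-\min_{\overline B}\theta^*F<1.
\]
By (\ref{squeeze}), this is an open condition on the pair $(\theta,F)$.

A {\it splitting} is a probability measure $\mathfrak p$ on the set of zooms with $\theta(B)\subset B$, $h\leq1/2$ and $h^D\leq\delta\leq h^{-1/2}$, such that
\[
\int\mu_\theta\,d\mathfrak p(\theta)=\mu\qquad\mbox{and}\qquad\int h^{-1/8}\,d\mathfrak p<\infty.
\]
We measure the quality of a zoom by the multiplicative quantity
\[
\omega(\theta):=\delta\,h^{1-D}.
\]
For the zooms of a splitting we have $h\leq\omega\leq h^{-D}$, so $\log\omega$ is integrable. Given a splitting $\mathfrak p$ and a compact set of zooms $\Theta$, we say that $(\mathfrak p,\Theta)$ {\it improves} $F\in\K$ if the following properties hold:
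\begin{itemize}
\item[(a)] $\int\log\omega\,d\mathfrak p<0$.
\item[(b)] All elements of $\Theta$ are strictly admissible for $F$.
\item[(c)] $\mathfrak p$-almost every zoom is a dilation, or has the form $\theta'\circ\theta''$ where $\theta'\in\Theta$ and $\theta''$ is a dilation (possibly the identity).
\end{itemize}
In that case $\mathfrak p$-almost every zoom is admissible for $F$. Only (b) involves $F$, so the functions improved by a given pair form an open subset of $\K$. We call $F$ {\it improvable} if some pair improves it.

Our first lemma will take care of the part of $\mu$ about which we know nothing.

\begin{lemma}\label{LEMdil}
Let $\rho$ be a Lipschitz function with $0\leq\rho\leq\mu$ and let $h_0\in(0,1/2]$. There is a measure $\mathfrak q$, carried by dilations with $z\in\supp\rho$ and $h\leq h_0$, such that $\int\mu_\theta\,d\mathfrak q=\rho$. Moreover, $\int h^{-1/8}d\mathfrak q$ is bounded in terms of $h_0$ and the Lipschitz constant of $\rho$.
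\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMdil}]
We compute Lipschitz constants for a right-invariant Riemannian distance. Let $\mu_k$ be the image of $\mu$ by $\pi_{16^{-k},4^k,0}$. The convolution
\[
\nu*\mu_k(y):=\int\nu(yx^{-1})\,d\mu_k(x)
\]
does not increase Lipschitz constants. It is the integral of $\mu_\theta$ over the zooms $\theta=(z,16^{-k},4^k,0)$ with respect to $\nu(z)\,dz$. Choose $k_0$ so that, for $k\geq k_0$ and $z\in\supp\mu$, these zooms are dilations with $h\leq h_0$. For $y\in\supp\mu$ and $x\in\supp\mu_k$, the points $yx^{\pm1}$ lie within distance $C4^{-k}$ of $y$.

Let $L_k:=2^{k-k_0}\mathrm{Lip}(\rho)$ and define
\[
\rho_{k_0}:=\rho,\qquad\nu_k:=\bigl(\rho_k-CL_k4^{-k}\bigr)^+,\qquad\rho_{k+1}:=\rho_k-\nu_k*\mu_k.
\]
By induction, $\rho_k$ is $L_k$-Lipschitz and $0\leq\rho_{k+1}\leq\min\{\rho_k,2CL_k4^{-k}\}$. Therefore $\rho=\sum_k\nu_k*\mu_k$, and $\nu_k$ has mass $O(2^{-k})$. The last assertion follows because $(16^{-k})^{-1/8}=2^{k/2}$.
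\end{proof}

\subsection{Every solution is improvable}

\begin{lemma}\label{LEMsmooth}
If $F\in\K$ is smooth on $\Omega$, then it is improvable.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMsmooth}]
Take $\beta\in C_c^\infty(\Omega)$ with $0\leq\beta\leq\mu/2$ and mass $b>0$. For $z\in\Omega$, let $\gamma_z$ be the integral curve of $E_0+\sum_{i\geq1}(E_iF)E_i$ with $\gamma_z(0)=z$. Let $P_z\in\mathcal P_D$ be the Taylor polynomial at $0$ of its control $EF\circ\gamma_z$. For small $h$ we set
\[
\delta:=h^D,\qquad\theta_z:=(z,h,\delta,P_z),
\]
so that $\omega(\theta_z)=h$.

Join $o$ to a point $x$ by a horizontal curve of bounded length. Along its image by $\theta_z$ we have $d\gamma=h\bigl(E_0+P_z(ht)\cdot E\bigr)dt+h\delta\,E\cdot d\mathbf x$. Gronwall's lemma gives $\theta_z(x)=\gamma_z(ht(x))+O(h\delta)$, and therefore
\[
EF(\theta_z(x))=P_z(ht(x))+O(h\delta),
\]
uniformly for $z\in\supp\beta$ and bounded $x$. By (\ref{scaling}) and (\ref{HJ}), $E(\theta_z^*F)=O(h)$ and $E_0(\theta_z^*F)=O(h^2)$ on bounded sets. Integrating along horizontal curves, we see that $\theta_z^*F$ has oscillation $O(h)$ on $\overline B$. So for small $h$ the compact set $\Theta:=\{\theta_z\,\vert\,z\in\supp\beta\}$ consists of strictly admissible zooms.

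As $h\to0$, the maps $z\mapsto\theta_z(x)$ tend to the identity in $C^2$ near $\supp\beta$, uniformly for $x\in B$. The density $\beta_h:=\int\mu_{\theta_z}\beta(z)\,dz$ is the $\mu$-average of the images of $\beta$ by these maps. Hence it tends to $\beta$ in $C^1$, with support in a fixed compact subset of $\Omega$. For small $h$, the function $\mu-\beta_h$ is thus nonnegative, with Lipschitz constant bounded independently of $h$. We apply Lemma \ref{LEMdil} to it with $h_0=1/2$, and add the image of $\beta(z)\,dz$ by $z\mapsto\theta_z$. This gives a splitting $\mathfrak p$ with
\[
\int\log\omega\,d\mathfrak p\leq b\log h+O(1),
\]
which is negative for small $h$.
\end{proof}

We will compose splittings at random, in the following way. Suppose that $\mathcal U_1,\ldots,\mathcal U_l$ are closed subsets of $\K$ and that the pair $(\mathfrak p_i,\Theta_i)$ improves all elements of $\mathcal U_i$. Given $F\in\K$, let $Z_i$ be the set of zooms $\theta$ with $\theta(B)\subset B$ such that $\theta^*F$ belongs to $\mathcal U_i$ up to an additive constant. This set is closed, because $\theta_k\to\theta$ implies that $\theta_k^*F$ epi-converges to $\theta^*F$ on $B$. A {\it step} from $\theta\in\bigcup_iZ_i$ consists in taking the least $i$ with $\theta\in Z_i$, drawing $\theta'$ with law $\mathfrak p_i$, and moving to $\theta\circ\theta'$. The new zoom is almost surely admissible for $F$, and
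\begin{equation}\label{martingale}
\int\mu_{\theta\circ\theta'}\,d\mathfrak p_i(\theta')=\mu_\theta.
\end{equation}

\begin{lemma}\label{LEMall}
Every $F\in\K$ is improvable.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMall}]
The improvable functions form an open subset of the compact set $\K$. By Proposition \ref{PROPheat} and Lemma \ref{LEMsmooth}, this open set contains the closure of $\{\mathfrak d\leq\eta\}$ for some $\eta>0$. We cover that closure by finitely many closed sets $\mathcal U_i$ as above, and take $c>0$ with $\int\log\omega\,d\mathfrak p_i\leq-c$ for all $i$.

Let $F\in\K$, and let $O'$ and $\mathfrak m$ be given by Proposition \ref{PROPdefect}. Take $\beta\in C_c^\infty(O')$ with $0\leq\beta\leq\mu$ and mass $b>0$. Choose $h_0\leq 1/2$ so small that the dilations with $z\in\supp\beta$ and $h\leq h_0$ map $B$ into $O'$, and that
\begin{equation}\label{h0}
8h_0\int\beta\,d\mathfrak m\leq b\eta.
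\end{equation}
Apply Lemma \ref{LEMdil} to $\beta$ and to $\mu-\beta$. The sum of the two measures is a splitting. Let $\theta_0$ be a random dilation with this law, and let $\mathcal E$ be the event, of probability $b$, that $\theta_0$ is drawn from the part corresponding to $\beta$.

We define $\theta_1,\theta_2,\ldots$ as follows. Set $M_j:=\mathbf 1_{\mathcal E}\int\mu_{\theta_j}\,d\mathfrak m$. If $\mathcal E$ occurs and $2h_0M_j\leq\eta$, then $\mathfrak d(F_{\theta_j})\leq\eta$ by Proposition \ref{PROPdefect}, and we obtain $\theta_{j+1}$ by making a step from $\theta_j$. Otherwise we stop, which means that the sequence is constant from then on. By (\ref{martingale}), $M_j$ is a nonnegative martingale with mean $\int\beta\,d\mathfrak m$. By Doob's inequality and (\ref{h0}), the probability that $2h_0M_j$ ever exceeds $\eta$ is at most $b/4$.

Choose an integer $k$ with $ckb/2>\mathbb E\log\omega(\theta_0)$. Then choose a compact set of zooms $Z$ which contains $\theta_0,\ldots,\theta_k$ with probability at least $1-b/4$. We modify the process by stopping also when $\theta_j\notin Z$. With probability at least $b/2$, the first $k$ steps are still made. Each step changes $\log\omega$ by at most $-c$ in conditional expectation, so
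\[
\mathbb E\log\omega(\theta_k)\leq\mathbb E\log\omega(\theta_0)-ckb/2<0.
\]
The law $\mathfrak p$ of $\theta_k$ is a splitting, by (\ref{martingale}) and because $h$ and $\delta$ are multiplicative. The set
\[
\Theta:=\bigcup_i\bigl\{\theta\circ\theta'\,\vert\,\theta\in Z\cap Z_i,\ \theta'\in\Theta_i\bigr\}
\]
is compact and consists of zooms that are strictly admissible for $F$. Property (c) follows by considering the last step, if any, in which the zoom drawn is not a dilation. Hence $(\mathfrak p,\Theta)$ improves $F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROPflat}]
By Lemma \ref{LEMall}, we can cover the whole of $\K$ by finitely many closed sets $\mathcal U_i$, each improved by one pair $(\mathfrak p_i,\Theta_i)$. Since $\int\log\omega\,d\mathfrak p_i<0$, $h\le\omega\leq h^{-D}$ and $h^{-1/8}$ is integrable, we have $\int\omega^\epsilon d\mathfrak p_i<1$ for all $i$ if $\epsilon>0$ is small. We can then choose $\epsilon'>0$ such that
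\[
\int\omega^\epsilon h^{-\epsilon'}\,d\mathfrak p_i\leq1\qquad\forall i.
\]
Given $F$ and $H$, start from the identity and make steps until $h\leq H$. This takes at most $\log_2(2/H)$ steps. The final zoom $\theta$ is admissible for $F$ and satisfies $\delta\geq h^D$. Moreover,
\[
\mathbb E\,\mu_\theta=\mu\qquad\mbox{and}\qquad\mathbb E\bigl[\omega^\epsilon h^{-\epsilon'}\bigr]\leq1.
\]
Hence the probability that $\omega(\theta)>1$ is at most $H^{\epsilon'}$. If the final $h$ is less than $H^2$, then one of the steps drew a zoom with $h<H$, which has probability at most $C\log_2(2/H)H^{1/8}$. So (\ref{range}) holds with probability at least $1-CH^c$. Since $\mu_\theta$ is carried by $\theta(\Omega)$ and has mean $\mu$, the result follows.
\end{proof}

\section{Proof of Theorem \ref{THMcontact}}\label{SECContact}

\subsection{Ample paths}\label{SECAmple}

Let $X_1,\ldots,X_m$ be a frame of $\Delta$ near a point $y$. For a control $w$ on a small interval $[-\tau,0]$, let $\gamma$ be the solution of $\dot\gamma=\sum w_iX_i(\gamma)$ with $\gamma(0)=y$. We define $Y^w(s):\R^m\to T_yM$ by letting $Y^w(s)v$ be the image of $\sum v_iX_i(\gamma(s))$ by the flow of $\sum w_iX_i$ from time $s$ to time $0$. The differential of the end-point mapping at $w$ is $v\mapsto\int Y^wv$.

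If $w$ is smooth, with Taylor series $\sum w_js^j$, then $Y^w$ has a Taylor series $\sum Y_js^j$. Each $Y_j$ is a polynomial in $w_0,\ldots,w_{j-1}$, whose coefficients are given by brackets of the $X_i$ at $y$. The path is {\it ample} at $y$ if the images of the $Y_j$ span $T_yM$. This property does not depend on the frame or on the regular parametrization of the path (see \cite[Chapter 3]{abr}).

For an orthonormal frame, the normal geodesic with co-vector $p\in T_y^*M$ at time $0$ is the one whose control satisfies $w=p\circ Y^w$.

\subsection{Approximate normality}

The statement of Theorem \ref{THMcontact} is local. We fix a compact set $K\subset M\setminus S$ inside a chart on which $\Delta$ has an orthonormal frame $X_1,\ldots,X_m$. By the Ball-Box Theorem, there is an integer $\varkappa\ge1$ such that
\begin{equation}\label{holder}
d_{SR}(y,y')\leq C|y-y'|^{1/\varkappa}\qquad\mbox{near } K.
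\end{equation}
For $t>0$ we set $f(t,y):=d_{SR}(S,y)^2/2t$. Along a horizontal path with control $u$, the increment of $f(t,\gamma(t))$ is at most $\frac12\int|u|^2$. Equality holds along minimizing geodesics which leave $S$ at time $0$. By a {\it minimizing control} of $(t,y)$ we mean the control, near $s=0$, of a minimizing geodesic $[-t,0]\to M$ from $S$ to $y$.

\begin{proposition}\label{PROPapprox}
For every $D\geq2$ there is $C>0$ such that the following holds for almost every $(t,y)\in[1,2]\times K$ and all sufficiently small $H=2^{-j}$, with norms taken in $L^2(-H^4,0)$. For every minimizing control $u$ of $(t,y)$, there is $a\in[H^{4D+3},CH^{2D}]$ such that:
\begin{itemize}
\item[(i)] The distance from $u$ to $\mathcal P_D$ is at most $C\sqrt a$.
\item[(ii)] For every control $w$ with $\|w-u\|^2\leq a$, there is $p\in T_y^*M$ with $|p|\leq Ca^{1-\varkappa}$ and $\|w-p\circ Y^w\|\leq C\sqrt a$.
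\end{itemize}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{PROPapprox}]
Set $\sigma:=\varkappa(4D+5)$ and $N:=\sigma(D+1)$.\\

\noindent Step 1: Lifting to $\G$.\\
Let $\mathbb F$ be the free nilpotent group of rank $m$ and step $\sigma$, with dilations $\mathrm{dil}_r$, and let $x\mapsto\bar x$ be the homomorphism $\G\to\mathbb F$ which kills $e_0$. An element $\zeta$ of the Lie algebra of $\mathbb F$ is a Lie polynomial of degree at most $\sigma$, so it defines a vector field $X_\zeta$ on the chart. Let $y\cdot\exp\zeta$ be the image of $y$ by the time-one flow of $X_\zeta$.

Consider elements $q,q'\in\mathbb F$ of homogeneous norm $O(H)$ and controls of $L^1$ norm $O(H)$. The following identities hold uniformly near $K$, up to errors $O(H^\sigma)$:
\begin{itemize}
\item $(y\cdot q)\cdot q'=y\cdot(qq')$;
\item if a control steers the identity to $q$ in $\mathbb F$, then it steers $y$ to $y\cdot q$ in $M$;
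\item $Y^w(s)v=X_\zeta(y)$, where $\zeta$ is the projection of $\mathcal Y^w(s)v$.
\end{itemize}
Indeed, in each case the two sides have the same expansion in the operators $X_{i_1}\cdots X_{i_k}$ with $k\leq\sigma$ (see \cite{rs} and \cite[Chapter 2]{as04}).

Let $L\geq1$ be a large constant. For $(t_0,y_0)$ in a fixed small neighborhood of $[1,2]\times K$, define
\[
\Phi(x):=\bigl(t_0+Ht(x),\ y_0\cdot\mathrm{dil}_{LH}\bar x\bigr),\qquad\tilde f:=\frac{f\circ\Phi-f(t_0,y_0)}{L^2H}.
\]
To a control $\hat u$ in $\G$ corresponds the control $u(s)=L\hat u(s/H)$ in $M$, whose action is $L^2H$ times that of $\hat u$. Up to errors $O(H^\sigma)$, the map $\Phi$ sends trajectories of bounded length in a bounded set to the corresponding horizontal paths. By (\ref{holder}), such errors affect $\tilde f$ by $O(H^{4D+4})$.

Let $\Sigma\subset\{t=-2\}$ be a compact set which contains the starting points of all trajectories from $\{t=-2\}$ to $B$ with $|\hat u|\leq1$. For $x\in B$, let $F(x)$ be the minimum of $\tilde f(x')$ plus the action, over all trajectories from points $x'\in\Sigma$ to $x$. By weak compactness and dynamic programming, $F$ is a solution on $B$.

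For small $H$ we have $|\tilde f|\leq C_0/L$ on $B\cup\Sigma$, with $C_0$ independent of $L$. We fix $L\geq4C_0$ larger than the speeds of the minimizing geodesics under consideration. Lifting such a geodesic gives $F\leq\tilde f+O(H^{4D+4})$. The optimal trajectories for $F$ have bounded length, and projecting them gives the opposite inequality. Thus
\begin{equation}\label{close}
|F-\tilde f|=O(H^{4D+4})\quad\mbox{on } B,
\end{equation}
and $F-\inf F\in\K$ for small $H$.\\

\noindent Step 2: Property (i).\\
Let $\theta=(z,h,\delta,P)$ be admissible for $F$ and satisfy (\ref{range}), and let $x=\theta(x_0)$ with $x_0\in\Omega$. We claim that, for small $H$, (i) and (ii) hold at $(t,y):=\Phi(x)$ with
\[
a:=L^2HA,\qquad\mbox{where}\quad A:=h\delta^2\in[H^{4D+2},H^{2D-1}].
\]
Set $Q(s):=P(s+t(x)-t(z))$. Consider a trajectory of duration at most $H^3$ which ends at $x$ and has control $\hat w$. By (\ref{control}), its preimage by $\theta$ has duration at most $H$ and action $\frac1{2A}\int|\hat w-Q|^2$. If this action is bounded, the preimage stays within distance $O(\sqrt H)$ of $x_0$, hence in $B$.

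Let $u$ be a minimizing control of $(t,y)$, and suppose that $\int_{-s}^0|\hat u-Q|^2=6A$ for some $s\leq H^3$. By (\ref{close}), the trajectory with control $\hat u$ on $[-s,0]$ which ends at $x$ is calibrated by $F$ up to an error $o(A)$. Its preimage has action $3$, so the increment of $\theta^*F$ along it is $3+o(1)$. This contradicts admissibility. Hence $\int_{-H^3}^0|\hat u-Q|^2\leq6A$, which gives (i).\\

\noindent Step 3: Property (ii).\\
Let $\|w-u\|^2\leq a$ and $\|v\|^2\leq a$, and set $\xi:=\int_{-H^3}^0\mathcal Y^{\hat w}\hat v$. Starting from $x$, run backward with the control $\hat w$, then forward with the control $\hat w+\hat v/k$, and repeat this $k$ times. By (\ref{variation}), the end-point of this horizontal curve tends to $x\exp\xi$ as $k\to\infty$.

The preimage of the curve by $\theta$ is built in the same way from $x_0$, with controls of bounded $L^2$ norm on an interval of length at most $H$. So its end-point tends to $x_0\exp\xi'$, where $|\xi'|=O(\sqrt H)$, and this point lies in $B$. Along each of the $k$ round trips, $\chi_\theta$ increases by $\frac1k\int Q\cdot\hat v$. Since $\osc_B\theta^*F\leq1$, we obtain
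\begin{equation}\label{linear}
\Bigl|F(x\exp\xi)-F(x)-\int Q\cdot\hat v\Bigr|\leq A.
\end{equation}
By Step 2, we may replace $Q$ by $\hat w$ here, at the cost of an error $O(A)$.

On the other hand, $\Phi(x\exp\xi)=(t,y')$, where $y'=y\cdot\exp\zeta+O(H^\sigma)$ and $\zeta$ is the projection of $\int\mathcal Y^wv$. Gronwall's lemma gives
\[
|y'-y|\leq C|X_\zeta(y)|+O(H^\sigma)\leq C\Bigl|\int Y^wv\Bigr|+O(H^\sigma).
\]
Combining this with (\ref{holder}), (\ref{close}) and (\ref{linear}), we find
\[
\Bigl|\int w\cdot v\Bigr|\leq Ca+C\Bigl|\int Y^wv\Bigr|^{1/\varkappa}.
\]
The right-hand side is at most $2Ca$ when $|\int Y^wv|\leq a^\varkappa$. By homogeneity, every $v\in L^2$ therefore satisfies
\[
\Bigl|\int w\cdot v\Bigr|\leq 2C\sqrt a\,\|v\|+2Ca^{1-\varkappa}\Bigl|\int Y^wv\Bigr|.
\]
The Hahn--Banach Theorem, applied on the graph of $v\mapsto\int Y^wv$, yields (ii).\\

\noindent Step 4: The exceptional set.\\
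All the constants above are uniform in $(t_0,y_0)$. Let $\mathcal N_H$ be the set of $(t,y)\in[1,2]\times K$ at which the conclusion fails for a given small $H$. It is the projection of a Borel set of triples $(t,y,u)$, so it is Lebesgue measurable. By Proposition \ref{PROPflat} and Steps 2 and 3, we have $\mu(\Phi^{-1}(\mathcal N_H))\leq CH^c$ for every $(t_0,y_0)$. For fixed $x\in B$, the map $(t_0,y_0)\mapsto\Phi(x)$ is $C^1$-close to the identity. Integrating in $(t_0,y_0)$, we infer by Fubini's Theorem that $\mathcal N_H$ has measure $O(H^c)$. The Borel--Cantelli Lemma completes the proof.
\end{proof}

\subsection{End of the proof}

By Fubini's Theorem, for almost every $y\in K$ there is $t\in[1,2]$ such that the conclusion of Proposition \ref{PROPapprox} holds at $(t,y)$ for all $D$. We fix such a pair and a minimizing geodesic $\gamma$ from $S$ to $y$, which we reparametrize on $[-t,0]$. Let $u$ be its control near $0$. Given $k\geq1$, we take for $D$ a multiple of $4$ greater than $12k+6$.

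We first expand $u$, by Campanato's argument. By (i), for all small $\tau=16^{-j}$ there is a polynomial of $\mathcal P_D$ within distance $C\tau^{D/4}$ of $u$ in $L^2(-\tau,0)$. Set $\alpha:=D/4-1/2$, which is not an integer and exceeds $k+1$. The coefficients of degree $i$ of two consecutive polynomials differ by $O(\tau^{\alpha-i})$. So these coefficients converge at that rate if $i<\alpha$, and they are $O(\tau^{\alpha-i})$ if $i>\alpha$. The limits define a polynomial $P=\sum_{i<\alpha}P_is^i$ with
\begin{equation}\label{taylor}
\|u-P\|_{L^2(-\tau,0)}=O(\tau^{D/4})\qquad\mbox{as }\tau\to0.
\end{equation}
Each coefficient $P_i$ is determined by $u$ and does not depend on $D$.

Now let $w$ be equal to $P$ on $[-H^{12},0]$ and to $u$ on $[-H^4,-H^{12})$. By (\ref{taylor}), $\|w-u\|^2=O(H^{6D})$, which is less than $a$ for small $H$. On $[-H^{12},0]$ we have $Y^w=Y^P$. So (ii) gives co-vectors $p_H$, bounded by a fixed power of $1/H$, such that
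\[
\|P-p_H\circ Y^P\|_{L^2(-H^{12},0)}=O(H^D).
\]
The function $Y^P$ is smooth and does not depend on $H$. Thanks to the bound on $p_H$, the estimate remains true if we replace $Y^P$ by a Taylor polynomial $\sum Y_is^i$ of sufficiently high degree. By equivalence of norms on polynomials of that degree,
\[
|P_i-p_H\circ Y_i|=O(H^{D-12i-6})\qquad\forall i\leq k,
\]
and the right-hand side tends to $0$. The image of the linear map $p\mapsto(p\circ Y_i)_{i\leq k}$ is closed, so the affine space
\[
\bigl\{p\in T_y^*M\,\vert\,P_i=p\circ Y_i\ \ \forall i\leq k\bigr\}
\]
is nonempty. These affine spaces decrease as $k$ increases, hence they have a common point $p$.

Let $\bar\gamma$ be the normal geodesic with co-vector $p$ at $y$, and let $\bar u=p\circ Y^{\bar u}$ be its control. Since $Y_i$ depends only on the coefficients of the control of degree less than $i$, an induction shows that $\bar u$ has Taylor series $\sum P_is^i$. By (\ref{taylor}), $\|u-\bar u\|_{L^2(-\tau,0)}$ vanishes to infinite order as $\tau\to 0$. In particular $\bar u(0)\neq0$, because $|u|$ is a positive constant. By Gronwall's lemma, $\gamma-\bar\gamma$ and $Y^u-Y^{\bar u}$ vanish to infinite order at $s=0$.

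Finally, if $\gamma$ is singular, then there is a nonzero $\nu\in T_y^*M$ with $\nu\circ Y^u\equiv0$ near $0$. It follows that $\nu\circ Y_i=0$ for all $i$, so $\bar\gamma$ is not ample at $y$. This proves Theorem \ref{THMcontact}, and Corollary \ref{COR2} with it.

\section{Proof of Theorem \ref{THM}}\label{SECGeneric}

Let $K$ be a compact subset of a chart on which $\Delta$ is trivial, and let $R>0$. For a metric $g$, let $\mathcal Z_{K,R}(g)$ be the set of $y\in K$ for which some $p\in T_y^*M$ with $|p|\leq R$ generates a normal geodesic of unit speed that is not ample at $y$. Failure of ampleness is a closed condition on $(g,y,p)$. Hence $\mathcal Z_{K,R}(g)$ is compact and depends upper semicontinuously on $g$. By outer regularity of the Lebesgue measure, the sets
\[
\mathcal O_{K,R}:=\bigl\{g\ \vert\ \mathrm{vol}\bigl(\mathcal Z_{K,R}(g)\bigr)<1/R\bigr\}
\]
are open.

\begin{proposition}\label{PROPdense}
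For every metric $g$, there are arbitrarily small functions $\phi\in C^\infty(M)$ such that $e^\phi g\in\mathcal O_{K,R}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{PROPdense}]
Let $X_1,\ldots,X_m$ be a $g$-orthonormal frame on the chart. For $y\in K$, let $\mathcal S_k(y)$ be the algebraic set of $(w_0,\ldots,w_k)\in\R^{m(k+1)}$ for which the images of $Y_0,\ldots,Y_k$ do not span $T_yM$. The sets
\[
K_k:=\bigl\{y\in K\,\vert\,\mathrm{codim}\,\mathcal S_k(y)>n\bigr\}
\]
are Borel, since they are defined by semialgebraic conditions on a jet of the frame. By Proposition \ref{PROPjets}, they increase to $K$. We fix $k$ with $\mathrm{vol}(K\setminus K_k)<1/R$.

Let $\psi$ be a smooth function, compactly supported in the chart and equal to $1$ near $K$. We consider the metrics $\rho_qg$, where $\rho_q:=1+\psi q$ and $q$ ranges over a small ball $\mathcal Q$ around $0$ in the space of polynomials of degree at most $k$ on the chart. Set $h_i(p):=p(X_i)$. Up to a change of time, the normal geodesics of unit speed of $\rho_qg$ are the projections of the trajectories of zero energy of the Hamiltonian $\frac12\sum h_i^2-\frac12\rho_q$. Along any trajectory of this Hamiltonian, the control in the frame $X_1,\ldots,X_m$ is $w_i=h_i$, and
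\[
\dot w_i=\sum_jw_j\,p\bigl([X_j,X_i]\bigr)+\tfrac12X_i\rho_q.
\]
Fix $y\in K_k$, start from $p\in T_y^*M$, and suppose that $V:=\sum h_i(p)X_i(y)\neq0$. By induction, for $1\leq j\leq k$ we have
\[
w_i^{(j)}(0)=\tfrac12\,D^j\rho_q(y)\bigl(X_i(y),V,\ldots,V\bigr)+r_{i,j},
\]
where $r_{i,j}$ depends only on $p$ and on the derivatives of $\rho_q$ at $y$ of order less than $j$. The symmetric tensors $X_i(y)V^{j-1}$, $1\leq i\leq m$, are linearly independent, and $p\mapsto w(0)$ is onto. So the map which sends $(p,q)$ to the $k$-jet of $w$ is a submersion on $\{V\neq0\}$.

The preimage of $\mathcal S_k(y)$ is therefore a countable union of submanifolds of $T_y^*M\times\mathcal Q$ of codimension greater than $n$, and its projection to $\mathcal Q$ is negligible. Thus, for every $y\in K_k$, we have $y\notin\mathcal Z_{K,R}(\rho_qg)$ for almost every $q$. By Fubini's Theorem, $K_k\cap\mathcal Z_{K,R}(\rho_qg)$ is negligible for almost every $q\in\mathcal Q$. For these $q$ we have $\rho_qg\in\mathcal O_{K,R}$.
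\end{proof}

Let $\mathcal R$ be the intersection of the sets $\mathcal O_{K,R}$, where $K$ runs through a countable cover of $M$ and $R$ through the positive integers. Given $g$, each set $\{\phi\,\vert\,e^\phi g\in\mathcal O_{K,R}\}$ is open in $C^\infty(M)$. It is dense by Proposition \ref{PROPdense}, applied to the metrics conformal to $g$. Since $C^\infty(M)$ is a Baire space, $\{\phi\,\vert\,e^\phi g\in\mathcal R\}$ is a dense $G_\delta$ set, and so $\mathcal R$ is a dense $G_\delta$ set of metrics.

If $g\in\mathcal R$, then all the sets $\mathcal Z_{K,R}(g)$ are negligible, because they increase with $R$. So every complete $g\in\mathcal R$ satisfies the assumption of Corollary \ref{COR2}, and Theorem \ref{THM} is proved.

\section{Final comments}\label{SECComments}

\subsection{The Goh condition}

When $S=\{x\}$, the assumption of Corollary \ref{COR2} can be weakened. The end-point of a geodesic which is both normal and singular is a critical value of the exponential map. Hence almost every point of $\Abn(x)$ is reached by a minimizing geodesic with no normal lift, and such a geodesic has an abnormal lift satisfying the Goh condition \cite{as99}. We may then choose the co-vector $\nu$ at the end of Section \ref{SECContact} so that it also annihilates the transported brackets $[X_i,X_j]$. It is therefore enough to assume that, at almost every $y$ and along every nonconstant normal geodesic through $y$, the Taylor coefficients of the transported fields $X_i$ and $[X_i,X_j]$ together span $T_yM$.

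\subsection{Prescribed metrics}

Our results do not decide the conjecture for a given metric which has non-ample normal geodesics through a set of positive measure. This is the case of the left-invariant metrics on a Carnot group with singular lines, although Theorem \ref{THM} applies to arbitrarily small conformal perturbations of them. For such metrics Theorem \ref{THMcontact} still holds, but contact of infinite order need not mean coincidence. We do not know the answer to the following:\\

\noindent {\bf Open question.} For an arbitrary complete smooth structure and almost every $y$, is every minimizing geodesic from $x$ to $y$ normal on some final interval?

\appendix

\section{A Bernstein inequality for analytic families}

Inequalities of the following type are classical, see for instance \cite{ry}. We include a short proof of the version used in Section \ref{SECLap}.

\begin{proposition}\label{PROPBernstein}
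Let $I$ be a compact interval of positive length, $\Pi$ a compact semialgebraic set and $\varphi$ a real-analytic function near $I\times\Pi$. There is $C>0$ such that
\[
\max_I|\partial_s\varphi(\cdot,p)|\leq C\int_I|\varphi(s,p)|\,ds\qquad\forall p\in\Pi.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{PROPBernstein}]
The functions $M_0(p):=\max_I|\varphi(\cdot,p)|$ and $M_1(p):=\max_I|\partial_s\varphi(\cdot,p)|$ are subanalytic, and $M_1$ vanishes where $M_0$ does. Suppose that $M_1/M_0$ is unbounded on $\{M_0>0\}$. By the curve selection lemma for subanalytic sets (see \cite{bm}), there is an analytic arc $p(\epsilon)$ along which $M_0>0$ for $\epsilon>0$ and $M_1/M_0\to\infty$ as $\epsilon\downarrow0$. But we can write $\varphi(s,p(\epsilon))=\epsilon^k\psi(s,\epsilon)$, with $\psi$ analytic and $\psi(\cdot,0)\not\equiv0$. So the ratio has a finite limit, a contradiction.

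Hence $M_1\leq CM_0$. It follows that $|\varphi(\cdot,p)|\geq M_0(p)/2$ on an interval whose length is bounded from below independently of $p$, which gives the result.
\end{proof}

\section{Jets of non-ample paths}

For analytic distributions, results of the following kind are due to Sontag \cite{sontag} and to del Pino and Shin \cite{ps}; see also Bhowmick \cite{bhowmick} for the smooth case. We keep the notation of Sections \ref{SECAmple} and \ref{SECGeneric}.

\begin{proposition}\label{PROPjets}
For every $y$, the codimension of $\mathcal S_k(y)$ in $\R^{m(k+1)}$ is nondecreasing in $k$ and tends to infinity.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{PROPjets}]
We first show that every $k$-jet is the jet of an ample polynomial control. Among the polynomial controls with the given $k$-jet, choose $w$ for which the span $W$ of the images of all the $Y_j$ has maximal dimension. Take $l\geq k$ such that the images of $Y_0,\ldots,Y_l$ already span $W$. If $v$ is a polynomial divisible by $s^{l+1}$, then $w+v$ gives the same $Y_0,\ldots,Y_l$. By maximality, all the Taylor coefficients of $Y^{w+v}$ take their values in $W$.

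Let $\tilde X_i(s)$ be the pull-back of $X_i$ by the flow of $w$ from time $0$ to time $s$, so that $\tilde X_i(0)=X_i$. Set $\tilde X_v(s):=\sum v_i(s)\tilde X_i(s)$. By the variations formula \cite[Chapter 2]{as04}, the $i$-th column of $Y^{w+v}(s)$ has the formal expansion
\[
\sum_{r\geq0}\int_0^s\!\int_0^{s_r}\!\!\cdots\int_0^{s_2}\bigl[\tilde X_v(s_1),\bigl[\ldots,\bigl[\tilde X_v(s_r),\tilde X_i(s)\bigr]\ldots\bigr]\bigr](y)\,ds_1\cdots ds_r.
\]
Fix indices $i_1,\ldots,i_r$ and integers $a_1,\ldots,a_r\geq l+2$. Take $v=\sum_jc_js^{a_j-1}\mathbf e_{i_j}$, where $\mathbf e_1,\ldots,\mathbf e_m$ is the standard basis of $\R^m$. The coefficient of $c_1\cdots c_r\,s^{a_1+\cdots+a_r}$ is
\[
\sum_{\pi\in\mathfrak S_r}\frac{\bigl[X_{i_{\pi(1)}},\bigl[\ldots,\bigl[X_{i_{\pi(r)}},X_i\bigr]\ldots\bigr]\bigr](y)}{a_{\pi(1)}\,(a_{\pi(1)}+a_{\pi(2)})\cdots(a_{\pi(1)}+\cdots+a_{\pi(r)})},
\]
and it belongs to $W$. Multiply it by $a_1\cdots a_r$ and let all the ratios $a_{j+1}/a_j$ tend to infinity. Only the identity permutation survives, so $[X_{i_1},[\ldots,[X_{i_r},X_i]\ldots]](y)\in W$. Since $\Delta$ is totally nonholonomic, $W=T_yM$.

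For $k'\geq k$ we have $\mathcal S_{k'}(y)\subset\mathcal S_k(y)\times\R^{m(k'-k)}$, so the codimension is nondecreasing. Let $\mathcal C$ be one of the finitely many irreducible components of $\mathcal S_k(y)$. By the first part of the proof, for large $k'$ the irreducible set $\mathcal C\times\R^{m(k'-k)}$ is not contained in $\mathcal S_{k'}(y)$. It therefore meets $\mathcal S_{k'}(y)$ in a set of smaller dimension. Hence, unless $\mathcal S_k(y)$ is empty, the codimension of $\mathcal S_{k'}(y)$ exceeds that of $\mathcal S_k(y)$ for large $k'$.
\end{proof}

\end{document}
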